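\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{rem}[lem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\LL}{\mathcal L}
\newcommand{\GG}{\mathcal G}
\newcommand{\EE}{\mathcal E}
\newcommand{\RR}{\mathcal R}
\newcommand{\TT}{\mathcal T}
\newcommand{\tF}{\widetilde F}
\newcommand{\mm}{\mathfrak m}
\newcommand{\step}[2]{\medskip\noindent\textit{Step #1: #2.}}

\title[From Boltzmann to Leray far from equilibrium]{From Boltzmann to Leray solutions for initial data far from equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that renormalized solutions of the hard sphere Boltzmann equation in $\R^3$ converge, for all times and up to extraction, to Leray--Hopf solutions of the incompressible Navier-Stokes-Fourier system, for data that need not be close to equilibrium. The initial density, velocity and temperature are within $O(\eps)$ of a constant state. The distribution itself may be at distance of order one from every Maxwellian, with polynomial tails and little regularity. Thus the bound $O(\eps^2)$ on the relative entropy, on which the theory of weak hydrodynamic limits rests, is not assumed: we show that a nonlinear initial layer creates it. This layer changes the initial data of the fluid at leading order. The main tool is an inf-convolution of the relative entropy with a polynomially weighted quadratic norm, which is almost non-increasing along every renormalized solution.
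\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The models}

\subsubsection{The Boltzmann equation}
The density $F(t,x,v)\ge0$ of a gas of hard spheres in $\R^3$, with Mach and Knudsen numbers equal to $\eps$, solves
\begin{equation}\label{B}\tag{B$^\eps$}
\eps^2\partial_tF+\eps v\cdot\nabla_xF=Q(F,F),\qquad F(0)=F_\ini .
\end{equation}
The symmetric bilinear operator $Q$ is given by
\begin{gather*}
Q(a,b)=Q^+(a,b)-\tfrac12(a\nu_b+b\nu_a),\qquad \nu_a=a*|\cdot|,\\
Q^+(a,b)=\iint|v-v_*|\,a'b'_*\,d\sigma\,dv_*,\qquad v',v'_*=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma,
\end{gather*}
where $d\sigma$ is the uniform probability on $\mathbb S^2$, $a'=a(v')$, and so on. Let $dB=|v-v_*|\,d\sigma\,dv_*\,dv$, $M=(2\pi)^{-3/2}e^{-|v|^2/2}$ and $h(n)=n\log n-n+1$. The local relative entropy and its dissipation are
\[
H_x=\int Mh(F/M)\,dv,\qquad D_x=\frac14\int(F'F'_*-FF_*)\log\frac{F'F'_*}{FF_*}\,dB,
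\]
and $H(F)$, $D(F)$ denote their integrals in $x$.

Whenever $H(F_\ini)<\infty$, there is a \emph{renormalized solution} \cite{DL,Lions}; see \cite[Definition 2.1 and Theorem 2.2]{GSR}. This is a function $F\in C(\R_+;L^1_{\rm loc})$ such that $\Gamma(F/M)$ solves the equation given by the chain rule for each $\Gamma\in C^1$ with $|\Gamma'(n)|\lesssim(1+n)^{-1/2}$. We include in the definition the local conservation of mass and the inequality
\begin{equation}\label{entropy}
H(F(t))+\eps^{-2}\int_0^tD(F)\,dt'\le H(F_\ini).
\end{equation}
Uniqueness should not be expected in this class (see \cite{OAI} for counterexamples on the torus), and our statements concern all such solutions.

\subsubsection{Micro-macro decomposition}
We write $L=2Q(M,\cdot)$ and $\LL\phi=-M^{-1}L(M\phi)$. On $L^2(Mdv)$, the operator $\LL$ is self-adjoint and non-negative, with a spectral gap and kernel spanned by $1,v,|v|^2$. The \emph{macroscopic part} $\Pi f$ of $f$ is the element of $M\ker\LL$ with the same mass, momentum and energy as $f$.

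\subsubsection{The hydrodynamic model}
The incompressible Navier-Stokes-Fourier system is
\begin{equation}\label{INSF}\tag{INSF}
\begin{gathered}
\partial_tu+\nabla\cdot(u\otimes u)+\nabla p=\mu\Delta u,\qquad \nabla\cdot u=0,\\
\partial_t\theta+\nabla\cdot(u\theta)=\kappa\Delta\theta .
\end{gathered}
\end{equation}
With $\mathsf A=v\otimes v-\frac13|v|^2\mathrm{Id}$ and $\mathsf B=\frac12(|v|^2-5)v$, the coefficients are $\mu=\frac1{10}\int\mathsf A:\LL^{-1}\mathsf A\,Mdv$ and $\kappa=\frac2{15}\int\mathsf B\cdot\LL^{-1}\mathsf B\,Mdv$. Weak solutions are taken in $L^\infty_tL^2_x\cap L^2_t\dot H^1_x$ and weakly continuous in time. We call one a \emph{Leray--Hopf solution} if, for all $t\geq0$,
\begin{equation}\label{leray}
\frac12\|u(t)\|_{L^2}^2+\mu\int_0^t\|\nabla u\|_{L^2}^2\le\frac12\|u(0)\|^2_{L^2}.
\end{equation}
This inequality makes $u$ coincide with the strong solution as long as there is one \cite{LR}. The Leray projector is denoted by $\mathbb P$.

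\subsubsection{Hydrodynamic limits}
There are two theories of the limit $\eps\to0$, and both start near $M$.

The first deals with strong solutions of the form $M+\eps f^\eps$. Bardos and Ukai \cite{BU} treated small data, and Gallagher and Tristani \cite{GT} large ones, on the lifespan of the strong fluid solution. Gervais \cite{Ger} allowed polynomial tails, using the splitting of \cite{GMM,BMM}. See \cite{GL} for a general framework and \cite{CGT} for critical regularity. This theory stops at the first singular time of \eqref{INSF}.

The second is the program of Bardos, Golse and Levermore \cite{BGL}. It is global in time, and was completed by Golse and Saint-Raymond \cite{GSR04,GSR} and by Levermore and Masmoudi \cite{LM}. We shall use the following result.

\begin{theo}[{\cite[Theorem 2.4]{GSR}}]\label{thm:GSR}
Let $F^\eps$ solve \eqref{B} in the renormalized sense, conserve mass locally, and satisfy
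\begin{equation}\label{scaling}
H(F^\eps(t))+\eps^{-2}\int_0^tD(F^\eps)\,dt'\le\mathsf H_\eps=O(\eps^2),\qquad t\geq0 .
\end{equation}
Then $f^\eps=(F^\eps-M)/\eps$ is weakly relatively compact in $L^1_{\rm loc}(dt\,dx;L^1_v)$. Its limit points have the form
\begin{equation}\label{limit}
f^0=\Big(u\cdot v+\theta\,\frac{|v|^2-5}2\Big)M,
\end{equation}
where $(u,\theta)$ is a weak solution of \eqref{INSF}. Its initial data are the weak limits of $\mathbb P\int vf^\eps(0)\,dv$ and $\int(\frac15|v|^2-1)f^\eps(0)\,dv$.
\end{theo}

In \cite{GSR} this is stated with $\mathsf H_\eps=H(F^\eps(0))$. The entropy inequality enters the proof only through the resulting bounds \cite[Proposition 2.3]{GSR}, that is, through \eqref{scaling}.

Hypothesis \eqref{scaling} is a restriction on the microscopic state of the gas, whereas a low Mach number limit should only restrict the macroscopic fields. It already fails for the data of \cite{Ger}: for $F_\ini=M+\eps a(x)\jv^{-k}$, with $0\le a\in C_c$, $a\neq0$ and $k>6$, the entropy is of order $\eps$ up to a logarithm. For a gas that is really out of equilibrium, it is of order one. These are the data we treat.

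\subsection{Statement of the main result}
Let $\jv=(1+|v|^2)^{1/2}$ and $\omega_0=\langle x\rangle^{-4}\jv^{-9}$. Let $E$ be the Hilbert space with norm
\[
\|f\|_E^2=\iint\frac{f^2}{M+\omega_0}\,dx\,dv .
\]
It is the sum of the Gaussian space $L^2(M^{-1}dxdv)$ and a polynomial space, and it requires no regularity. We call $G_\ini(x,v)$ an \emph{admissible profile} if, for some $A,R_0>0$,
\begin{equation}\label{profile}
\begin{gathered}
0\le G_\ini\le A\jv^{-9},\qquad \jv^{9/2}\nabla_xG_\ini\in L^2_{x,v},\\
\Pi G_\ini=M,\qquad G_\ini=M\ \text{ for }|x|\ge R_0 .
\end{gathered}
\end{equation}
No smallness and no lower bound are required. For each $x$, let $G(s,x,\cdot)$ be the conservative solution of the homogeneous equation $\partial_sG=Q(G,G)$ with datum $G_\ini(x,\cdot)$. Its total stress and heat flux are
\[
\Sigma=\int_0^\infty\!\!\int v\otimes v\,(G-M)\,dv\,ds,\qquad \mathsf q=\int_0^\infty\!\!\int v|v|^2G\,dv\,ds .
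\]
We shall see that they belong to $H^1_x$.

\begin{theo}\label{thm:main}
Let $G_\ini$ be an admissible profile, and let
\[
F^\eps_\ini=G_\ini+\eps f^\eps_\ini\ge0,\qquad f^\eps_\ini\to f_\ini\ \text{ in }E .
\]
Then $H(F^\eps_\ini)$ is bounded, and the following holds for every family $F^\eps$ of renormalized solutions of \eqref{B} with these data.
\begin{enumerate}
\item[(i)] There is a time $t_\eps=C\eps^2|\log\eps|$ such that
\[
H(F^\eps(t))+\eps^{-2}\int_{t_\eps}^tD(F^\eps)\,dt'\le C'\eps^2\qquad\text{for all }t\ge t_\eps .
\]
\item[(ii)] The family $f^\eps=(F^\eps-M)/\eps$ is weakly relatively compact in $L^1_{\rm loc}([0,\infty)\times\R^3_x;L^1_v)$. Each limit point has the form \eqref{limit}, where $(u,\theta)$ is a global Leray--Hopf solution of \eqref{INSF} with initial data
\begin{equation}\label{slip}
\begin{aligned}
u_\ini&=\mathbb P\Big(\int vf_\ini\,dv-\nabla\cdot\Sigma\Big),\\
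\theta_\ini&=\int\Big(\frac{|v|^2}5-1\Big)f_\ini\,dv-\frac15\nabla\cdot\mathsf q .
\end{aligned}
\end{equation}
\item[(iii)] If $u_\ini$ generates a strong solution on $[0,T)$, for instance in the sense of Fujita and Kato, then the whole family converges strongly in $L^1_{\rm loc}([0,T)\times\R^3_x;L^1_v)$.
\end{enumerate}
\end{theo}

\begin{rem}
Every divergence free $u_\ini\in L^2$ and every $\theta_\ini\in L^2$ are reached. The data need not be well-prepared: \eqref{leray} holds with the energy of $u_\ini$ alone, with no contribution from the acoustic waves or from the layer. The one derivative required of $G_\ini$ is the one that puts $\nabla\cdot\Sigma$ in $L^2$.
\end{rem}

\begin{rem}
The initial macroscopic fields do not determine the limit. Take $f^\eps_\ini=0$ and $G_\ini=M+\alpha a(x)\,v_1v_2M\mathbf 1_{|v|\le R}$, with $0\ne a\in C^\infty_c$ and $\alpha$ small. This gas has exactly uniform density and temperature, and zero velocity. Yet Lemma \ref{lem:lin} gives
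\[
\Sigma=\alpha\mu_R\,a\,(e_1\otimes e_2+e_2\otimes e_1)+O(\alpha^2),
\]
where $\mu_R\to\mu$ as $R\to\infty$. Hence $u_\ini\neq0$ for $R$ large and $\alpha$ small.
\end{rem}

\begin{rem}
We do not construct strong solutions of \eqref{B}, and the polynomial part of the data must decay in $x$. Beyond the strong lifespan we obtain convergence only along subsequences, and we do not obtain the local energy inequality.
\end{rem}

\subsection{Notations}
We write $|y|_m=\|\jv^my\|_{L^2_v}$, with corresponding space $L^2_m$, and $[y,z]=\int yz\jv^9dv$. Thus $|[y,z]|\le|y|_4|z|_5$ and $\|\jv^2y\|_{L^1_v}\lesssim|y|_4$. We set $\Delta\phi=\phi'+\phi'_*-\phi-\phi_*$ for functions of $v$. In the proofs we use the kinetic time $s=t/\eps^2$, in which \eqref{B} reads
\[
\TT F=Q(F,F),\qquad \TT=\partial_s+\eps v\cdot\nabla_x .
\]
Constants may depend on $G_\ini$ and $f_\ini$, but not on $\eps$.

\subsection{Main reductions}
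The layer must dissipate an entropy of order one while leaving only $O(\eps^2)$ behind. This has to be shown for solutions that may concentrate or contain vacuum. The entropy relative to $G$ is of no direct use, since its derivative contains terms quadratic in $F$ that nothing controls. We compare $F$ with an approximate solution $\GG$ through
\begin{equation}\label{eta}
\eta=\min_{j}\Big\{Mh\Big(1+\frac{F-\GG-j}M\Big)+\frac{j^2}{2\omega}\Big\},\qquad\omega=e^{-\lambda s}\omega_0 .
\end{equation}
The minimization splits $F$ pointwise into $\GG-M$, a part $\tF>0$ measured by the entropy, and a part $j$ measured in a polynomial $L^2$ norm. The derivative of $\eta$ with respect to $F$ equals both $\log(\tF/M)$ and $j/\omega$. The first expression gives the H-theorem for $\tF$. The second gives the dissipativity of large velocities for $j$.

Initially $\iint\eta=O(\eps^2)$, and $\eta$ tends to the usual entropy density as $\omega\to0$. We show that $\iint\eta$ is almost non-increasing, which gives (i). Theorem \ref{thm:GSR} then applies from time $t_\eps$. To reach \eqref{leray}, it remains to remove the acoustic energy from the entropy inequality.

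\subsection{Comparison with previous works}
To our knowledge, all derivations of Leray solutions from \eqref{B} assume \eqref{scaling} from the initial time. The correction of fluid data by the layer is Grad's \emph{initial slip} \cite{Grad}. In the compressible scaling it is a lower order effect, and nonlinear layers were studied there for smooth data by Lachowicz \cite{Lach}. Arkeryd, Esposito and Pulvirenti \cite{AEP} constructed strong solutions near homogeneous ones. Lions \cite{Lions} proved weak-strong uniqueness for renormalized solutions by an $L^1$ estimate. Here we need a quadratic estimate, uniform in time.

The separation into a Gaussian and a polynomial part comes from \cite{Mou,GMM,BMM,Ger}, where the parts solve a coupled system. What is new is to define them by a pointwise minimization, which makes sense for renormalized solutions. Section \ref{sec:gauss} modulates both the entropy and its dissipation, as in Saint-Raymond's work on the Euler limit \cite{SR}. It also uses the acoustic expansion of Ellis and Pinsky \cite{EP}, and dispersion as in \cite{DG}.

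\subsection{Outline of the paper}
Section \ref{sec:poly} contains the bounds on $Q$. In Section \ref{sec:hom} we construct the approximate solution. Section \ref{sec:layer} is the core of the paper and studies \eqref{eta}. Section \ref{sec:gauss} treats the acoustic waves, and Section \ref{sec:proof} concludes.

\section{Study in the polynomial space}\label{sec:poly}

The two lemmas of this section are $L^2$ versions of Povzner's inequality, in the spirit of \cite{GMM}.

\begin{lem}\label{lem:Q}
For every $\delta>0$,
\begin{gather}
|Q^+(a,b)|_4\le(\tfrac49+\delta)\|a\|_{L^1}|b|_5+C_\delta|a|_5|b|_4,\label{Q+}\\
|Q(a,b)|_4\lesssim|a|_4|b|_5+|a|_5|b|_4,\qquad \|Q^+(a,b)\|_{L^\infty}\lesssim|a|_1|b|_1.\label{Qb}
\end{gather}
The first bound in \eqref{Qb} holds for the gain and loss terms separately.
\end{lem}

\begin{proof}
We may assume $a,b\ge0$. Let $\mathsf c$ and $\mathsf s$ be the cosine and sine of half the angle between $\sigma$ and $v-v_*$. Then $d\sigma=2\mathsf c\,d\mathsf c\,dn$, where $n$ is uniform on the unit circle orthogonal to $v-v_*$, and
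\[
v'=\mathsf c^2v+\mathsf s^2v_*+\mathsf{cs}|v-v_*|n .
\]
Since $|v-v_*||n\cdot v|\le|v\times v_*|$, we have $|v'|\le\mathsf c|v|+\mathsf s|v_*|$. Hence
\[
\langle v'\rangle^4\le(1+\delta)\mathsf c^4\jv^4+C_\delta\mathsf s^4\langle v_*\rangle^4 .
\]
Moreover $|v'-v_*|=|v'_*-v|=\mathsf c|v-v_*|$ and $|v'-v|=\mathsf s|v-v_*|$. By rotation invariance, for fixed $\mathsf c$,
\[
\iint\phi'\,dn\,dv=\iint\phi'_*\,dn\,dv_*=\mathsf c^{-3}\!\int\phi,\qquad\iint\phi'\,dn\,dv_*=\mathsf s^{-3}\!\int\phi .
\]
For $\phi\geq0$ with $\|\phi\|_{L^2}=1$, write $\int Q^+(a,b)\jv^4\phi=\int a_*b\,\langle v'\rangle^4\phi'\,dB$, and use $|v-v_*|\le\jv+\langle v_*\rangle$. Apply the Cauchy--Schwarz inequality in $v$ to the term with $\mathsf c^4$, and in $v_*$ to the term with $\mathsf s^4$. Since $\int_0^1\mathsf c^{5/2}\,2\mathsf c\,d\mathsf c=\frac49$, the integral is at most
\[
\tfrac49(1+\delta)\big(\|a\|_{L^1}|b|_5+\|\jv a\|_{L^1}|b|_4\big)+C_\delta\|\jv b\|_{L^1}|a|_5 .
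\]
This gives \eqref{Q+}. The loss terms are handled by $\nu_a\lesssim\jv|a|_4$. Finally, $|v-v_*|\lesssim\langle v'\rangle\langle v'_*\rangle$ and the Cauchy--Schwarz inequality in $v_*$ give
\[
Q^+(a,b)\lesssim|a|_1|b|_1\int_0^1(\mathsf{cs})^{-3/2}\mathsf c\,d\mathsf c,
\]
and this integral is finite.
\end{proof}

\begin{lem}\label{lem:diss}
Given $A_1>0$, there are $c_0,C,R>0$ and $\delta_0\in(0,\frac14]$ with the following property. If
\begin{equation}\label{adm1}
|\GG-G|\le\delta_0\sqrt M\ \text{ for some }G\ge0\text{ with }\Pi G=M,\ |G|_5\le A_1,
\end{equation}
then, for all $y\in L^2_5$,
\[
[2Q(\GG,y),y]\le-c_0|y|_5^2+C\|y\|^2_{L^2(|v|\le R)} .
\]
\end{lem}

\begin{proof}
Jensen's inequality gives $\nu_G\ge|v|\ge\jv-1$. By \eqref{Q+},
\[
[2Q(G,y),y]\le(\tfrac89+2\delta-1)|y|_5^2+C_\delta|y|_{9/2}|y|_5 .
\]
Now $|y|_{9/2}\le R^{-1/2}|y|_5+C_R\|y\|_{L^2(|v|\le R)}$. By \eqref{Qb}, replacing $G$ with $\GG$ costs at most $C\delta_0|y|_5^2$.
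\end{proof}

\section{Bounds and asymptotics of the homogeneous flow}\label{sec:hom}

Consider data with $0\le G(0)\le A\jv^{-9}$ and $\Pi G(0)=M$. We use three known facts on the homogeneous hard sphere equation, with constants depending only on $A$.
\begin{itemize}
\item There is a unique conservative solution \cite{MW}.
\item It satisfies $G(s)\le C\jv^{-9}$ for all $s\geq0$ \cite{Car,Ark}.
\item It satisfies $\|G(s)-M\|_{L^1}\le Ce^{-cs}$ \cite{Mou}.
\end{itemize}

By interpolation, $|G-M|_4$ decays exponentially. We have
\[
(\partial_s+\nu_G)(G-M)=Q^+(G+M,G-M)-M\nu_{G-M},
\]
and $\nu_G\ge c>0$ because $G$ is bounded and has unit mass. By \eqref{Qb}, $\|G-M\|_{L^\infty}$ therefore decays exponentially as well. Interpolating again, there is $\lambda_0>0$ such that
\begin{equation}\label{relax}
|G(s)-M|\le Ce^{-\lambda_0s}\jv^{-7}.
\end{equation}

\begin{lem}\label{lem:lin}
There is $\lambda_1\in(0,\lambda_0]$ such that the following holds. Let $\bar G$ be the half-sum of two solutions as above. For $y(0)\in L^2_{9/2}$ and $\RR\in L^2(e^{\lambda_1s}ds;L^2_4)$, the equation $\partial_sy=2Q(\bar G,y)+\RR$ has a unique solution in $C(L^2_{9/2})\cap L^2_{\rm loc}(L^2_5)$. With $y_\infty=\Pi y(0)+\int_0^\infty\Pi\RR\,ds$,
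\[
\int_0^\infty e^{\lambda_1s}\big(|y-y_\infty|_5^2+|\partial_sy|_4^2\big)ds\lesssim|y(0)|_{9/2}^2+\int_0^\infty e^{\lambda_1s}|\RR|_4^2\,ds .
\]
\end{lem}

\begin{proof}
Lemmas \ref{lem:Q} and \ref{lem:diss} allow us to apply J.-L. Lions' theorem in the triple $L^2_5\subset L^2_{9/2}\subset L^2_4$. This gives well-posedness and the estimate on bounded intervals. Since $\Pi y-y_\infty=-\int_s^\infty\Pi\RR$, Hardy's inequality controls the macroscopic part.

For the microscopic part, let $w=\tau\jv^{-9}$ with $\tau>0$ fixed. The norm $(\int y^2/(M+w))^{1/2}$ is equivalent to $|y|_{9/2}$. Suppose $\Pi y=0$, and write $y=M\psi+j$ with $j=w\psi$. Then $\Pi(M\psi)=-\Pi j$. The spectral gap and Lemma \ref{lem:diss} give
\begin{align*}
\int\psi Ly&=-\int M\psi\LL\psi+\tau^{-1}[Lj,j]\\
&\le-(c-C\tau)\int M\psi^2-(c_0\tau^{-1}-C)|j|_5^2\le-c'|y|_5^2
\end{align*}
if $\tau$ is small. Apply this to $y^\perp=y-\Pi y$, which solves
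\[
\partial_sy^\perp=Ly^\perp+2Q(\bar G-M,y)+\RR^\perp .
\]
By \eqref{Qb} and \eqref{relax}, for $s$ large,
\[
\frac d{ds}\int\frac{(y^\perp)^2}{M+w}+c'|y^\perp|_5^2\lesssim e^{-2\lambda_0s}|\Pi y|_5^2+|\RR|_4^2 .
\]
Multiply by $e^{\lambda_1s}$ with $\lambda_1$ small and integrate. The bound on $\partial_sy$ then follows from the equation, since $Ly_\infty=0$.
\end{proof}

The difference $G(s,x)-G(s,x')$ solves this equation with $\RR=0$ and $y_\infty=0$. Taking difference quotients, we get
\begin{equation}\label{gradG}
\int_0^\infty\!\!\int e^{\lambda_1s}|\nabla_xG|_5^2\,dx\,ds\lesssim\int|\nabla_xG_\ini|_{9/2}^2\,dx .
\end{equation}
Also $G=M$ for $|x|\ge R_0$. In particular $\Sigma,\mathsf q\in H^1_x$, and we may define
\[
g_\infty M=\Pi f_\ini-\int_0^\infty\Pi(v\cdot\nabla_xG)\,ds,\qquad g_\infty\in L^2_x(\ker\LL).
\]
From now on, $\|\cdot\|$ and $(\cdot,\cdot)$ refer to $L^2(Mdv\,dx)$. The data \eqref{slip} are
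\begin{equation}\label{slip2}
u_\ini=\mathbb P\int vg_\infty M\,dv,\qquad\theta_\ini=\int(\tfrac15|v|^2-1)g_\infty M\,dv .
\end{equation}

\begin{lem}\label{lem:corr}
For each $\delta>0$ there is $\zeta=\varphi M+\zeta_0$, with $\varphi\in C_c^\infty(\R^3_x;\ker\LL)$ and $\zeta_0\in C_c^\infty([0,\infty)\times\R^6)$, such that
\begin{gather*}
\|\zeta(0)-f_\ini\|_E+\|\varphi-g_\infty\|\le\delta,\\
\int_0^\infty\!\!\int e^{\lambda_1s}\langle x\rangle^4\big|\partial_s\zeta-2Q(G,\zeta)+v\cdot\nabla_xG\big|_4^2\,dx\,ds\le\delta^2 .
\end{gather*}
\end{lem}

\begin{proof}
The map $f_\ini\mapsto g_\infty$ is continuous on $E$, so we may assume $f_\ini\in C_c^\infty$. For each $x$, solve $\partial_sy=2Q(G,y)-v\cdot\nabla_xG$ with $y(0)=f_\ini$. Then $y$ has bounded support in $x$, and $y_\infty=g_\infty M$.

By \eqref{gradG}, $y-y_\infty$ has finite norm in the space defined by the left side of Lemma \ref{lem:lin}, integrated in $x$. Test functions are dense in this space, and the trace at $s=0$ is continuous into $L^2_xL^2_{9/2}$. Approximate $y-y_\infty$ by $\zeta_0$ and $g_\infty$ by $\varphi$, with $x$-supports in a fixed ball. The residual equals
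\[
\big(\partial_s-2Q(G,\cdot)\big)(\zeta_0-y+y_\infty)-2Q(G-M,\varphi M-y_\infty),
\]
which is small by \eqref{Qb} and \eqref{relax}.
\end{proof}

\section{Study of the initial layer}\label{sec:layer}

\subsection{The regularized entropy}
In this subsection and the next, $(s,x)$ is fixed. Let $\tau\in(0,1]$, $\omega=\tau\jv^{-9}$ and $\ell=1+|\log\tau|$, so that $\tau\ell\le1$. Let $\GG=M+g$ satisfy \eqref{adm1} and
\begin{equation}\label{adm2}
|g|\le A_1\tau\jv^{-7}.
\end{equation}
Constants depend only on $A_1$. Given $F\ge0$, define $\psi(v)\in\R$ as the unique solution of
\[
F=Me^\psi+g+\omega\psi,
\]
and set
\[
\tF=Me^\psi,\qquad j=\omega\psi,\qquad k=g+j=F-\tF .
\]
This $j$ is the minimizer in \eqref{eta}. Hence
\[
\eta=Mh(e^\psi)+\tfrac12\omega\psi^2=\max_{\xi\in\R}\big\{(F-\GG)\xi-M(e^\xi-1-\xi)-\tfrac12\omega\xi^2\big\}.
\]
So $\eta$ is a smooth function of $(F-\GG,\omega)$, with partial derivatives $\psi$ and $-\psi^2/2$. We also use
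\begin{gather*}
N=\int\eta\,dv,\qquad \beta=Mh(F/M)-\eta,\qquad W=\ell\jv^2+\log_+\tF,\\
\tF=M+r^\flat+r^\sharp,\qquad r^\sharp=(\tF-M-\sqrt M)_+,
\end{gather*}
and the convex function $\Theta(z)=|z|\log(1+|z|)$. Note that $h(1+z)\lesssim\Theta(z)$ for $z\geq-1$, and $\Theta(2z)\le4\Theta(z)$.

\begin{lem}\label{lem:point}
The following pointwise bounds hold:
\begin{gather}
\psi_-\lesssim\ell\jv^2,\qquad|\psi|\lesssim W,\qquad|j|+|k|\lesssim\omega W,\label{p1}\\
k_-+\tF\,\Theta(k/\tF)\lesssim\omega\ell^2\jv^4,\qquad|\beta|\lesssim\omega W^2,\label{p2}\\
r^\sharp\jv^2+(r^\flat)^2M^{-1/2}+\log_+^2\tF+\log_+^4\tF\lesssim\eta .\label{p3}
\end{gather}
If moreover $|g|\le A_1\omega$, then $\eta\lesssim(F-\GG)^2/(M+\omega)$.
\end{lem}

\begin{proof}
If $\psi<\log\omega$, then $\tF\le\omega$, and $F\ge0$ gives $\omega|\psi|\le\omega+|g|$. This bounds $\psi_-$. The rest of \eqref{p1} follows from $\psi=\log\tF-\log M$ and \eqref{adm2}. The bound on $k_-$ follows from $k\ge g-\omega\psi_-$.

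Where $\tF\le1$, we have $|k|\lesssim\omega\ell\jv^2\lesssim1$, and
\[
\log(1+|k|/\tF)\le C-\log\tF\lesssim\ell\jv^2 .
\]
Where $\tF>1$, we have $\tF\Theta(k/\tF)\le k^2/\tF\lesssim\omega^2\ell^2\jv^4$. Together with the identity
\[
\beta=k\psi-\tfrac12\omega\psi^2+\tF h(1+k/\tF),
\]
this proves \eqref{p2}.

Where $r^\sharp>0$ or $\tF>1$, the ratio $n=\tF/M$ exceeds $M^{-1/2}>3$. So $Mh(n)\gtrsim\tF\log n\gtrsim\tF\jv^2$ there. Everywhere, $Mh(n)\gtrsim(\tF-M)^2/(M+|\tF-M|)$. This proves \eqref{p3}.

For the last claim, put $y=F-\GG\ge-M-A_1\omega$. In \eqref{eta}, choose $j=y$ if $M<\omega$, and $j=\min(y+M,0)$ otherwise. Then use $h(1+z)\le z^2$.
\end{proof}

\subsection{The collision inequality}
The weak form of $\int Q(F,F)\psi\,dv$ is
\[
I=\frac14\int(FF_*-F'F'_*)\,\Delta\psi\,dB .
\]
The point of the next lemma is that its right side is linear in $N$, however large $F$ is.

\begin{lem}\label{lem:key}
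If $N<\infty$, then $I$ is well defined in $[-\infty,\infty)$, and
\[
I-\int\psi\,Q(\GG,\GG)\,dv\le-\frac{c_0}{2\tau}|j|_5^2+C\ell^2\tau N .
\]
\end{lem}

\begin{proof}
Let $P=\tF\tF_*$, so that $\Delta\psi=\log(P'/P)$. Write $FF_*=P+X+Y$, with
\[
X=r^\sharp k_*+kr^\sharp_*,\qquad Y=(M+r^\flat)k_*+k(M+r^\flat)_*+kk_* .
\]

\step{1}{The large part is absorbed by the H-theorem}
We claim that $P+X\ge0$. If only $r^\sharp$ is non-zero, this follows from $r^\sharp\le\tF$ and $k_*\ge-\tF_*$. If both $r^\sharp$ and $r^\sharp_*$ are non-zero, then $\psi>0$ at both points. By \eqref{adm1}, $k\ge g\ge-M-\frac14\sqrt M\ge-\tF/2$ at both, and the claim follows again.

Young's inequality $a\log b\le h(a)+b-1$ now gives
\[
(P+X)\log(P'/P)\le Ph(1+X/P)+P'-P .
\]
Adding the same inequality with primed and unprimed variables exchanged,
\[
(P+X-P'-X')\Delta\psi\le Ph(1+X/P)+P'h(1+X'/P').
\]
We have
\[
\frac XP=\frac{r^\sharp}{\tF}\,\frac{k_*}{\tF_*}+\frac{r^\sharp_*}{\tF_*}\,\frac k{\tF},\qquad 0\le\frac{r^\sharp}{\tF}\le1 .
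\]
The convexity of $\Theta$ therefore yields
\[
Ph(1+X/P)\lesssim r^\sharp\,\tF_*\Theta(k_*/\tF_*)+r^\sharp_*\,\tF\Theta(k/\tF).
\]
By \eqref{p2} and \eqref{p3}, the contribution of $P+X$ to $I$ is at most
\[
C\int r^\sharp\jv\,dv\int\omega\ell^2\jv^5dv\lesssim\ell^2\tau N .
\]

\step{2}{Norms of the remaining parts}
By Hölder's inequality and \eqref{p3}, $|W|_{-4}\lesssim\ell+N^{1/4}$. Hence $\psi\in L^2_{-4}$, and
\begin{equation}\label{norms}
\begin{gathered}
|j|_5+|k|_5\lesssim\tau(\ell+N^{1/4}),\\
|j|_4^2\le2\tau N,\qquad|r^\flat|_5^2\lesssim\min(1,N).
\end{gathered}
\end{equation}
Since $\psi^2\lesssim(1+\psi_-^2)h(e^\psi)$, we also have
\begin{equation}\label{local}
\|j\|^2_{L^2(|v|\le R)}\lesssim\tau^2\ell^2N .
\end{equation}

\step{3}{The remaining parts are absorbed by the polynomial dissipation}
By \eqref{Qb} and Step 2, the contribution of $Y$ to $I$ converges absolutely. It equals
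\[
\int\psi\,\big\{Q(M+k,M+k)+2Q(r^\flat,k)\big\}\,dv .
\]
Now $M+k=\GG+j$ and $\psi=\tau^{-1}\jv^9j$. After subtracting $\int\psi Q(\GG,\GG)$, we are left with
\[
\tau^{-1}\big[\,2Q(\GG,j)+Q(j,j)+2Q(r^\flat,k),\,j\,\big].
\]
By Lemma \ref{lem:diss}, \eqref{Qb} and \eqref{local}, this is at most
\[
-\frac{c_0}{2\tau}|j|_5^2+C\ell^2\tau N+\frac C\tau\big(|j|_4^2|j|_5^2+|r^\flat|_5^2|k|_5^2\big).
\]
We estimate the last bracket by \eqref{norms}. If $N\le1$, it is $\lesssim\tau^2\ell^2N$. If $N\ge1$, it is $\lesssim\tau^4\ell^4N+\tau^2\ell^2N^{1/2}\lesssim\tau^2\ell^2N$.
\end{proof}

\subsection{A priori estimates}
We now let
\[
\tau=e^{-\lambda s}\langle x\rangle^{-4},\qquad0<\lambda\le\lambda_2:=\min(\lambda_1,\lambda_0/4,c_0/8),
\]
and take $\eps\le c_0/16$. The weight in $x$ makes $\beta$ integrable. Indeed, \eqref{p2} and \eqref{p3} give
\begin{equation}\label{beta}
\iint|\beta|\,dv\,dx\lesssim\iint\jv\omega W^2\,dv\,dx\lesssim e^{-\lambda s/2}\Big(1+\iint\eta\Big).
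\end{equation}
The same bound holds with $H(F)$ in place of $\iint\eta$. This is because $\tF\le F+C$ and $\int F\jv^2dv\lesssim1+H_x$.

\begin{lem}\label{lem:ode}
Let $\GG(s,x,v)$ satisfy \eqref{adm1} and \eqref{adm2} for almost every $(s,x)$. Assume that $\GG=M$ outside a ball in $x$, and that
\[
\TT\GG=Q(\GG,\GG)+\RR_1+\RR_2,\qquad\RR_i\in L^2_{\rm loc}(\R_+;L^2_xL^2_4).
\]
For a renormalized solution $F$, set
\[
\EE(s)=H(F_\ini)-\int_0^sD(F)\,ds'-\iint\beta(s).
\]
Then $\iint\eta(s)\le\EE(s)$, with equality at $s=0$. The function $\EE$ is absolutely continuous, and
\begin{equation}\label{ode}
\EE'\le Ce^{-\lambda s/2}\EE+C\int\tau^{-1}|\RR_1|_4^2\,dx+\iint|\psi\RR_2| .
\end{equation}
\end{lem}

\begin{proof}
The first assertion is \eqref{entropy}. We need to compute the evolution of $\beta$. Its derivative with respect to $F$ is $\gamma=\log(F/\tF)$.

\step{1}{Integrability}
Let $a=F'F'_*$, $b=FF_*$, $c=\tF F_*$ and $d=(a-b)\log(a/b)$. As $d$ is integrable, $a$ and $b$ vanish simultaneously almost everywhere, and we discard the set where they do. Then
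\[
-(a-b)\gamma=d+(a-b)\log(c/a).
\]
The last term is positive only if $a$ lies between $b$ and $c$. It is at most $c-a\le F_*k_-$ if $b<a<c$, and at most $F_*\tF\Theta(k/\tF)$ if $c<a<b$. By \eqref{p2},
\[
(a-b)\gamma\ge-d-CF_*\,\omega\ell^2\jv^4 .
\]
The right side is integrable for $dB\,dx\,ds$ on bounded time intervals. So are, for $dv\,dx\,ds$, the functions $\psi\TT\GG$ and $\psi^2\TT\omega$, by \eqref{p1} and \eqref{beta}.

\step{2}{The chain rule}
Renormalized solutions are mild solutions \cite[Lemma II.1]{DL}. That is, along almost every characteristic the gain and loss terms are locally integrable and $F$ is absolutely continuous. So is $\GG$. Along such a line,
\begin{equation}\label{chain}
\TT\beta=\gamma\,Q(F,F)+\psi\TT\GG+\tfrac12\psi^2\TT\omega .
\end{equation}
Only the term $Mh(F/M)$ needs a comment, at $F=0$. Replace $\log F$ by $\max(\log F,-n)$ in its derivative. Then let $n\to\infty$ by monotone convergence, the negative part being integrable by Step 1.

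Integrate \eqref{chain} over all characteristics. Since $\beta$ is integrable at each time, the positive part of $(a-b)\gamma$ is integrable as well. We may therefore symmetrize. As $\Delta\gamma=\log(a/b)-\Delta\psi$, we obtain $\int(a-b)\gamma\,dB=-D_x-I$. Thus
\[
\EE'=\int\Big(I-\int\psi\TT\GG\,dv-\frac12\int\psi^2\TT\omega\,dv\Big)dx .
\]

\step{3}{Conclusion}
We have $|\TT\omega|\le(\lambda+2\eps)\jv\omega$. So the last inner term is at most $\frac{c_0}{8\tau}|j|_5^2$. Also
\[
\Big|\int\psi\RR_1\,dv\Big|\le\tau^{-1}|j|_5|\RR_1|_4\le\frac{c_0}{8\tau}|j|_5^2+\frac C\tau|\RR_1|_4^2 .
\]
Lemma \ref{lem:key} and $\ell^2\tau\lesssim e^{-\lambda s/2}$ give \eqref{ode}.
\end{proof}

The choice $\GG=G$, $\RR_1=\eps v\cdot\nabla_xG$ is allowed by \eqref{relax} and \eqref{gradG}. It gives a stability estimate that requires no smallness.

\begin{cor}\label{cor:stab}
If $F_\ini\ge0$ and $F_\ini-G_\ini\in E$, then $H(F_\ini)<\infty$, and every renormalized solution satisfies
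\[
H(F(s))\lesssim\|F_\ini-G_\ini\|_E^2+\eps^2+e^{-\lambda_2s/2},\qquad s\ge0 .
\]
\end{cor}

\begin{proof}
Lemma \ref{lem:point} gives $\iint\eta(0)\lesssim\|F_\ini-G_\ini\|_E^2$. Conclude by \eqref{ode}, Grönwall's lemma and \eqref{beta}.
\end{proof}

To obtain \eqref{slip} and \eqref{leray}, we need the sharp constant.

\begin{prop}\label{prop:layer}
Under the assumptions of Theorem \ref{thm:main}, let $s_\eps=6|\log\eps|/\lambda_2$ and $\mathsf H_\eps=H(F^\eps_\ini)-\int_0^{s_\eps}D(F^\eps)\,ds$. Then
\[
\frac{F^\eps(s_\eps)-M}\eps\to g_\infty M\ \text{ in }L^1_{\rm loc}(\R^6),\qquad\limsup_{\eps\to0}\frac{\mathsf H_\eps}{\eps^2}\le\frac12\|g_\infty\|^2 .
\]
\end{prop}

\begin{proof}
Fix $\lambda\le\lambda_2$ and $\delta\in(0,1)$, and take $\zeta$ from Lemma \ref{lem:corr}. Let $S=|\log\eps|/(2\lambda)$, so that $e^{-\lambda S}=\sqrt\eps$. Let $\chi(s)$ decrease smoothly from $1$ to $0$ on $[S,S+1]$, with bounded derivative, and set
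\[
\GG=G+\eps\chi\zeta .
\]
For $\eps$ small, depending on $\zeta$, we have $\eps\chi|\zeta|\le\min(\delta_0\sqrt M,\omega)$ and $\zeta_0=0$ for $s\ge S$. So \eqref{adm1} and \eqref{adm2} hold, and $|g(0)|\lesssim\omega_0$, with constants independent of $\delta$. The residuals are $\RR_2=\eps\chi'\varphi M$ and
\begin{align*}
\RR_1={}&\eps\chi\big(\partial_s\zeta-2Q(G,\zeta)+v\cdot\nabla_xG\big)+\eps(1-\chi)v\cdot\nabla_xG\\
&+\eps^2\big(\chi v\cdot\nabla_x\zeta-\chi^2Q(\zeta,\zeta)\big).
\end{align*}
By Lemmas \ref{lem:corr} and \ref{lem:point} and by \eqref{gradG},
\begin{equation}\label{small}
\EE(0)+\int_0^\infty\!\!\int\tau^{-1}|\RR_1|_4^2\,dx\,ds\le C\delta^2\eps^2+o(\eps^2).
\end{equation}

\step{1}{The state at time $S$}
On $[0,S]$ we have $\RR_2=0$, so \eqref{ode} gives $\EE(S)\le C\delta^2\eps^2+o(\eps^2)$. Since $F-\GG=r^\flat+r^\sharp+j$, it follows from \eqref{p3} that, for compact $K$,
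\[
\|F(S)-\GG(S)\|_{L^1(K)}\le C_K\delta\eps+o(\eps).
\]
Moreover $G(S)-M=O(\eps^2)$ by \eqref{relax}. Letting $\eps\to0$ and then $\delta\to0$, we find that $(F^\eps(S)-M)/\eps\to g_\infty M$ in $L^1_{\rm loc}$. For $\lambda=\lambda_2/12$ we have $S=s_\eps$, which gives the first claim.

\step{2}{Removing the macroscopic part from $\GG$}
One has $|\psi|\le\sqrt{2h(e^\psi)}+\frac12\psi_-^2$. By \eqref{p1}, $\psi_-^2\lesssim\ell^2\jv^4h(e^\psi)$, and $h(e^\psi)\le1$ where $\psi<0$. On the support of $\RR_2$ we have $\ell\lesssim|\log\eps|$. Hölder's inequality thus gives
\begin{align*}
\iint|\psi\varphi|M&\le\|\varphi\|\sqrt{2\EE}+C_\delta|\log\eps|^2\EE^{3/4}\\
&\le(\|\varphi\|+\delta)\sqrt{2\EE}+C_\delta|\log\eps|^4\EE .
\end{align*}
On $[S,\infty)$, inequality \eqref{ode} becomes
\[
\EE'\le\alpha\EE+C\int\tau^{-1}|\RR_1|_4^2\,dx+\eps|\chi'|(\|\varphi\|+\delta)\sqrt{2\EE},
\]
where $\alpha=Ce^{-\lambda s/2}+C_\delta\eps|\log\eps|^4|\chi'|$. Note that $\int_S^\infty\alpha\to0$ and $\int|\chi'|=1$. With \eqref{small} and Step 1, we get
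\[
\sup_{s\ge S}\sqrt{2\EE(s)}\le\eps\big(\|g_\infty\|+C\delta+o(1)\big).
\]
Now take $\lambda=\lambda_2$, so that $s_\eps=12S$. By \eqref{beta}, $\iint|\beta(s_\eps)|\lesssim\eps^3$. Since $\mathsf H_\eps=\EE(s_\eps)+\iint\beta(s_\eps)$, the second claim follows.
\end{proof}

\section{Study in the Gaussian space}\label{sec:gauss}

We now move the origin of time to the end of the layer. Recall the orthogonal decomposition $g_\infty=g_{\rm inc}+g_{\rm ac}$, where, by \eqref{slip2},
\[
g_{\rm inc}=u_\ini\cdot v+\theta_\ini\tfrac{|v|^2-5}2,\qquad\widehat{g_{\rm ac}}(\xi)=\sum_\pm a_\pm(\xi)\,e_0^\pm .
\]
Here $e_0^\pm=\frac13|v|^2\pm c_*v\cdot n$, with $n=\xi/|\xi|$ and $c_*=\sqrt{5/3}$. These are eigenvectors of the compression of $v\cdot n$ to $\ker\LL$, for the simple eigenvalues $\pm c_*$.

\begin{prop}\label{prop:energy}
In Theorem \ref{thm:GSR}, assume that $f^\eps(0)\to g_\infty M$ in $L^1_{\rm loc}$ and that $\limsup\mathsf H_\eps/\eps^2\le\frac12\|g_\infty\|^2$. Then each limit point satisfies, for almost every $t$,
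\begin{equation}\label{joint}
\begin{aligned}
\tfrac12\|u(t)\|_{L^2}^2+\tfrac54\|\theta(t)\|_{L^2}^2&+\int_0^t\big(\mu\|\nabla u\|_{L^2}^2+\tfrac52\kappa\|\nabla\theta\|_{L^2}^2\big)\\
&\le\tfrac12\|u_\ini\|_{L^2}^2+\tfrac54\|\theta_\ini\|_{L^2}^2 .
\end{aligned}
\end{equation}
If equality holds on $[0,T)$, the convergence is strong in $L^1_{\rm loc}([0,T)\times\R^3_x;L^1_v)$.
\end{prop}

\begin{proof}
We work on $0\le s\le T_0/\eps^2$, with $T_0$ arbitrary. Let $\Gamma(n)=n-1$ for $n\le1$ and $\Gamma(n)=\log n$ for $n\ge1$. Set
\[
Z=\Gamma(F/M),\qquad z=\sqrt{F/M},\qquad q=z'z'_*-zz_* .
\]
Let $\|\cdot\|_\mm$ and $(\cdot,\cdot)_\mm$ refer to $L^2(d\mm\,dx)$, where $d\mm=MM_*dB$. Thus $(\LL\phi_1,\phi_2)=\frac14(\Delta\phi_1,\Delta\phi_2)_\mm$.

We have $\Gamma^2\le2h$, $(\sqrt n-1)^2\le h(n)$ and $\int q^2d\mm\le D_x$. Therefore
\begin{equation}\label{A}
\tfrac12\|Z(s)\|^2+\int_0^s\|q\|_\mm^2\le\mathsf H_\eps .
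\end{equation}
Moreover $|n-1-\Gamma(n)|\le h(n)$, so $f^\eps-MZ/\eps$ is $O(\eps)$ in $L^\infty_sL^1_{x,v}$. Define $V$ by $e^{-V^2/2}=\eps^{10}$.

\step{1}{The renormalized equation}
Let $\phi$ be supported in $|v|\le V$, and let $\bar\phi=\sup_v|\phi|$. We have $F'F'_*-FF_*=MM_*(q^2+2qzz_*)$. Also $z\Gamma'=\min(z,1/z)$, where $\Gamma'$ is evaluated at $F/M$. Hence
\[
|z\Gamma'z_*-1|\le|z-1|+|z_*-1| .
\]
Separating the regions $|v|\le V$, $\{|v|>V,\ F\le\sqrt M\}$ and $\{|v|>V,\ F>\sqrt M\}$, we find
\[
\int\jv M(z-1)^2dv\lesssim VH_x+\eps^4 .
\]
Since $2\int q\phi\,d\mm=-\frac12\int q\Delta\phi\,d\mm$, we deduce
\begin{equation}\label{ren}
\begin{aligned}
\Big|\iint Q(F,F)\Gamma'\phi+\tfrac12(q,\Delta\phi)_\mm\Big|\lesssim{}&\|\bar\phi\|_{L^\infty}D\\
&+V\sqrt D\,\big(\eps\|\bar\phi\|_{L^\infty}+\eps^2\|\bar\phi\|_{L^2}\big).
\end{aligned}
\end{equation}

\step{2}{The acoustic test function}
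Replace $a_\pm$ by functions in $C_c^\infty(\R^3\setminus\{0\})$, so that the resulting real function $g^\delta_{\rm ac}$ satisfies $\|g_{\rm ac}^\delta-g_{\rm ac}\|\le\delta$. Dropping the superscript $\pm$, solve
\[
\LL e_1=-(v\cdot n\mp c_*)e_0,\qquad\LL e_2=(v\cdot n\mp c_*)e_1+\gamma_*e_0 .
\]
The first equation is solvable because $e_0$ is an eigenvector. Because the eigenvalue is simple, the second becomes solvable after adding an element of $\ker\LL$ to $e_1$ and choosing
\[
\gamma_*=\frac{\int Me_1\LL e_1}{\int Me_0^2}>0 .
\]
By rotation invariance, $\gamma_*$ does not depend on $n$. By Lemma \ref{lem:growth}, each $e_i$ is a finite sum of smooth functions of $n$ multiplied by functions of $v$ that are $O(M^{-1/100})$. Define
\[
\phi=\mathbf 1_{|v|\le V}\operatorname{Re}\sum_\pm\mathcal F^{-1}\Big[e^{\mp ic_*\eps|\xi|s-\gamma_*\eps^2|\xi|^2s}a_\pm\big(e_0+i\eps|\xi|e_1+\eps^2|\xi|^2e_2\big)\Big].
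\]
The truncation changes this function by $O(\eps^4)$ in $L^2(\jv^2Mdvdx)$. Hence
\begin{equation}\label{phi1}
\|\TT\phi+\LL\phi\|\lesssim\eps^3,\qquad\|\phi\|\lesssim1,\qquad\phi(0)\to g_{\rm ac}^\delta .
\end{equation}
Let $\mathcal O$ be the set where the four velocities lie in $\{|v|\le V\}$. The dispersive estimate for the wave equation, with $\Delta e_0=0$, gives
\begin{equation}\label{phi2}
\|\bar\phi\|_{L^\infty}+\eps^{-1}\|\Delta\phi\|_{L^\infty(\mathcal O)}\lesssim\frac{\eps^{-1/10}}{1+\eps s},\qquad\|\bar\phi\|_{L^2}\lesssim\eps^{-1/10}.
\end{equation}
Outside $\mathcal O$ we have $|v|^2+|v_*|^2>V^2$. So there $\langle v-v_*\rangle\Delta\phi$ has norm $O(\eps^4)$ in $L^2(MM_*d\sigma dv_*dvdx)$.

\step{3}{The modulated inequality}
The difference $2q-\Delta Z$ is bounded by a constant times the sum of $(z-1)^2$ over the four velocities. We use this on $\mathcal O$, and the Cauchy--Schwarz inequality outside $\mathcal O$. This yields
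\[
|(2q-\Delta Z,\Delta\phi)_\mm|\lesssim\frac{V\eps^{29/10}}{1+\eps s}+\eps^4(\sqrt D+\eps).
\]
The integral of this over $[0,T_0/\eps^2]$ is $o(\eps)$. Recall that $\int D\,ds\lesssim\eps^2$. By \eqref{phi2}, the integral of the right side of \eqref{ren} is then $O(V\eps^{7/5})=o(\eps)$ too. Testing the equation for $Z$ against $\phi$, and using \eqref{phi1}, we obtain uniformly in $s$
\begin{align*}
(Z,\phi)(s)+\int_0^s(q,\Delta\phi)_\mm&=\eps(g_\infty,g_{\rm ac}^\delta)+o(\eps),\\
\tfrac12\|\phi(s)\|^2+\tfrac14\int_0^s\|\Delta\phi\|_\mm^2&=\tfrac12\|g_{\rm ac}^\delta\|^2+o(1).
\end{align*}
Multiply these by $-\eps$ and $\eps^2$ and add them to \eqref{A}. In the fluid time $t$, the result is
\begin{equation}\label{mod}
\frac12\Big\|\frac Z\eps-\phi\Big\|^2(t)+\int_0^t\Big\|\frac q{\eps^2}-\frac{\Delta\phi}{2\eps}\Big\|_\mm^2dt'\le\frac12\|g_\infty-g^\delta_{\rm ac}\|^2+o(1).
\end{equation}
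The right side tends to $\frac12\|g_{\rm inc}\|^2$ as $\eps\to0$ and then $\delta\to0$. This is the right side of \eqref{joint}.

\step{4}{Passage to the limit}
Along a subsequence, $Z/\eps\rightharpoonup g^0=f^0/M$ and $q/\eps^2\rightharpoonup q^0$ in $L^2$. The functions $\phi$ and $\Delta\phi/\eps$ are bounded in $L^2((0,T_0))$ with values in their respective spaces. By \eqref{phi2}, they tend to zero locally uniformly for $t>0$.

Apply \eqref{ren} to a fixed test function $\phi_1(t,x,v)$. In the limit we get
\[
\int(v\cdot\nabla_xg^0,\phi_1)\,dt=-\frac12\int(q^0,\Delta\phi_1)_\mm\,dt .
\]
Here $v\cdot\nabla_xg^0=\mathsf A:\nabla u+\mathsf B\cdot\nabla\theta$. By density we may take $\phi_1=\LL^{-1}(v\cdot\nabla_xg^0)$ on any time interval. This gives
\[
\|q^0\|_\mm^2\ge(\LL\phi_1,\phi_1)=\mu\|\nabla u\|_{L^2}^2+\tfrac52\kappa\|\nabla\theta\|_{L^2}^2 .
\]
Integrating \eqref{mod} against non-negative functions of $t$ and using weak lower semicontinuity, we obtain \eqref{joint}.

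Suppose that equality holds on $[0,T)$. The same argument shows that, for finite $T_0\le T$,
\[
\limsup_{\eps\to0}\int_0^{T_0}\|Z/\eps-\phi\|^2dt\le\int_0^{T_0}\|g^0\|^2dt+C\delta .
\]
So $Z/\eps-\phi$ is asymptotically within $C\sqrt\delta$ of its weak limit $g^0$. Since $\phi\to0$ in $L^2_{\rm loc}(dt\,dx;L^2(Mdv))$ and $\delta$ is arbitrary, $Z/\eps\to g^0$ in that space.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\step{1}{The entropy bound}
Corollary \ref{cor:stab} bounds $H(F^\eps_\ini)$. Let $t_\eps=\eps^2s_\eps$. Subtracting from \eqref{entropy} the dissipation on $[0,t_\eps]$, we see that $F^\eps(t_\eps+\cdot)$ satisfies \eqref{scaling}, with $\mathsf H_\eps$ as in Proposition \ref{prop:layer}. This proves (i).

\step{2}{The limit and its initial data}
Apply Theorem \ref{thm:GSR} to $F^\eps(t_\eps+\cdot)$. Separating the cases $F\le\sqrt M$ and $F>\sqrt M$, one has
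\[
\jv^2|F-M|\lesssim M^{1/5}\sqrt{Mh(F/M)}+Mh(F/M).
\]
With (i), this upgrades the convergence in Proposition \ref{prop:layer} to $L^1_{\rm loc}(dx;L^1(\jv^2dv))$. The initial data of the limit are therefore \eqref{slip2}, that is, \eqref{slip}.

The layer itself is negligible. For $K$ compact, the bound on the entropy gives
\[
\int_0^{t_\eps}\|f^\eps\|_{L^1(K\times\R^3)}\,dt\lesssim t_\eps/\eps\to0 .
\]
The time shift $t_\eps\to0$ affects neither weak nor strong limits.

\step{3}{The energy inequality}
By Propositions \ref{prop:layer} and \ref{prop:energy}, \eqref{joint} holds. By Lemma \ref{lem:theta}, the terms involving $\theta$ cancel exactly. What remains is \eqref{leray} for almost every $t$, hence for every $t$ by weak continuity. This proves (ii).

\step{4}{Strong convergence}
Under the assumption of (iii), weak-strong uniqueness identifies $u$ on $[0,T)$, and \eqref{leray} is an equality there. Lemma \ref{lem:theta}, applied to a difference of solutions, identifies $\theta$. So the limit point is unique on $[0,T)$ and \eqref{joint} is an equality. The last part of Proposition \ref{prop:energy} concludes the proof.\qed

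\appendix
\section{Technical estimates}

\begin{lem}\label{lem:growth}
Let $0<\delta<\frac12$. If $\xi\perp\ker\LL$ and $|\xi|\lesssim M^{-\delta}$, then $|\LL^{-1}\xi|\lesssim M^{-\delta}$.
\end{lem}

\begin{proof}
The function $y=\sqrt M\,\LL^{-1}\xi\in L^2$ solves $\nu_My=Ky+\sqrt M\xi$, where $K$ is Grad's integral operator. This operator maps $L^2$ to $L^\infty$, so $y$ is bounded. For $w=1$ and for $w=M^{1/2-\delta}$, its kernel satisfies
\[
\int|K(v,v_*)|\,w_*\,dv_*\lesssim\jv^{-1}w
\]
by \cite[Lemma 3]{Guo}. Hence, for $R$ large, $K_R=\mathbf 1_{|v|>R}\,\nu_M^{-1}K$ is a contraction both in $L^\infty$ and in $M^{1/2-\delta}L^\infty$. Since $y-K_Ry$ belongs to the second space, so does $y$.
\end{proof}

\begin{lem}\label{lem:theta}
Let $u\in L^\infty_tL^2_x$ be divergence free. Let $\theta\in L^\infty_tL^2_x\cap L^2_t\dot H^1_x$ be a weakly continuous solution of $\partial_t\theta+u\cdot\nabla\theta=\kappa\Delta\theta$. Then
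\[
\|\theta(t)\|_{L^2}^2+2\kappa\int_0^t\|\nabla\theta\|_{L^2}^2=\|\theta(0)\|_{L^2}^2 .
\]
\end{lem}

\begin{proof}
Let $\Phi_n$ be convex and smooth, with $\Phi_n(0)=\Phi_n'(0)=0$, $\Phi_n'$ bounded, and $\Phi_n''$ increasing to $1$ as $n\to\infty$. Mollify the equation in $x$ and multiply it by $\Phi_n'$ of the mollified solution. Since $u\cdot\nabla\theta\in L^2_tL^1_x$, the transport term converges to $\iint u\cdot\nabla\Phi_n(\theta)=0$. We obtain
\[
\int\Phi_n(\theta(t))+\kappa\int_0^t\!\!\int\Phi_n''(\theta)|\nabla\theta|^2=\int\Phi_n(\theta(0)),
\]
and conclude by monotone convergence.
\end{proof}

\end{document}
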